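\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\pb}{\overline{\mathfrak{p}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}

\title{Katz $p$-adic $L$-functions on the completed cohomology of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

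\begin{document}

\begin{abstract}
Let $F$ be a number field containing an imaginary quadratic field in which $p$ splits. We construct an integral endomorphism of the completed cohomology of $\GL_n$ over $F$ that interpolates, all at once, the critical $L$-values of the cuspidal representations whose weights lie in the range considered by Katz. No self-duality, condition at $p$, or residual hypothesis is needed, and the operator also acts on torsion classes. As an application we show that the $p$-adic $L$-functions of all these representations, at a fixed tame level, have only finitely many reductions modulo $p$.
\end{abstract}

\maketitle

\section{Introduction}

A $p$-adic $L$-function is usually attached to one automorphic representation, or to a family of representations that satisfy a local condition at $p$. The cohomological representations of a given tame level belong to a much larger object, the completed cohomology \cite{Em}, which also records the torsion classes and imposes no condition at $p$. In this article we study the following question: can a $p$-adic $L$-function be defined on the whole of completed cohomology?

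There is one situation where this is expected. Let $K\subset\C$ be an imaginary quadratic field in which $p=\p\pb$ splits, and let $F$ be a finite extension of $K$. Suppose that the Hodge--Tate weights of a Galois representation of $F$ are all negative above $\p$ and all non-negative above $\pb$. Then the Panchishkin condition holds for trivial reasons, and the conjectures of Loeffler \cite{Lo} predict a $p$-adic $L$-function on the unrestricted deformation space.

For $n=1$ and $F=K$ this function is the measure of Katz \cite{Ka76,Ka78}. Hecke characters of extensions of $K$ were studied by Colmez--Schneps \cite{CS}, and Kings--Sprang \cite{KS} have settled the case $n=1$ completely. For $n=2$ and base changes of elliptic modular forms, the same range of weights is interpolated by the function of Bertolini--Darmon--Prasanna \cite{BDP}. In higher rank, Eischen--Harris--Li--Skinner \cite{EHLS} treat ordinary families on unitary groups. These constructions for $n\geq2$ require a twist of the representation to be conjugate self-dual. In a different setting, Loeffler \cite{Lo} constructs Rankin--Selberg and triple product $p$-adic $L$-functions in which elliptic modular forms vary in universal families.

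For $\GL_n$ over $F$ there is a further difficulty. Classical points need not be dense in $p$-adic families \cite{CM}, so one cannot expect to obtain a function on the whole space by gluing the functions of individual representations. We construct it directly on integral cohomology.

To state the result we need some notation. Fix an isomorphism $\C\cong\C_p$ that induces the place $\p$ on $K$, and let $R$ be the ring of integers of $\C_p$, with residue field $\F$. Put $G=\GL_n$ over $F$, $F_p=F\otimes\Q_p$ and $d=[F:K]$. Fix a neat tame level $U^p=\prod_{v\nmid p}U_v$, with $U_v=G(\mathcal O_v)$ outside a finite set $S$. A \emph{level} is a compact open subgroup $U=U^pU_p$ with $U_p=\prod_{v\mid p}U_v$, and $Y_U$ is the corresponding locally symmetric space. A \emph{coefficient module} is an $R$-module $M=\varprojlim M/p^m$ with an action of $U_p$, such that on each $M/p^m$ some open subgroup acts trivially.

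Let $\Sigma$ be the set of $K$-embeddings $F\to\C$. A \emph{weight} consists of two non-increasing sequences $k_\sigma,j_\sigma\in\Z^n$ for each $\sigma\in\Sigma$. We write $V_{k,j}$ for the representation
\[
\rho(g)=\bigotimes_{\sigma\in\Sigma}{}^t\rho_{k_\sigma}(\sigma g)^{-1}\otimes\rho_{j_\sigma}(\overline{\sigma g}),
\]
where $\rho_\lambda$ has highest weight $\lambda$. A cuspidal automorphic representation $\pi$ of $G(\A_F)$ is \emph{in the Katz range} if it contributes to the cuspidal cohomology $H^q(Y_U,V_{k,j})$ for some $q$, some level $U$, and a weight with
\begin{equation}\label{eq:range}
k_{\sigma,n}\geq n,\qquad j_{\sigma,n}\geq0\qquad(\sigma\in\Sigma).
\end{equation}
This is the automorphic form of the condition on Hodge--Tate weights above. Any weight can be moved into this range by twisting with an algebraic Hecke character. For such $\pi$ we put
\begin{equation}\label{eq:Lp}
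L_p(\pi)=a^{|k|}b^{|j|}(2\pi i)^{dn(n-1)/2}\prod_{\sigma\in\Sigma}\prod_{r=1}^n(k_{\sigma,r}-r)!\cdot
\left.\frac{L^{S,p}(s,\pi)}{\prod_{v\mid\p}\gamma(s,\pi_v,\psi_v)}\right|_{s=\frac{1-n}{2}}.
\end{equation}
Here $|k|$ and $|j|$ are the sums of all entries, and $L^{S,p}$ is the Euler product over the finite places outside $S$ and prime to $p$. The constants $a,b$ are those of Theorem \ref{thm:katz}. Up to algebraic $p$-adic units they are $\Omega_p/\Omega$ and $2\pi i\,\Omega_p/\Omega$, where $\Omega$ and $\Omega_p$ are the complex and $p$-adic CM periods of $K$. Our main result is:

\begin{thm}\label{thm:main}
There are $R$-linear endomorphisms $\LL$ of the groups $H^q(Y_U,M)$, for all degrees, levels and coefficient modules, with the following properties.
\begin{enumerate}[(i)]
\item They commute with maps of coefficient modules, with pull-back to smaller levels, with translation by $G(F_p)$, and with the Hecke operators at places outside $S$ and prime to $p$.
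\item If $\pi$ is in the Katz range and has weight $(k,j)$, then $\LL$ acts on the contribution of $\pi$ to $H^q(Y_U,V_{k,j})$ as multiplication by $L_p(\pi)$.
\end{enumerate}
In particular $\LL$ is a Hecke and $G(F_p)$-equivariant endomorphism of $\varprojlim_m\varinjlim_{U_p}H^q(Y_U,R/p^m)$.
\end{thm}

Consider the product of the discrete rings $\End H^q(Y_U,M)$, over all $q$, all $U$, and all $M$ that are finite free over some $R/p^m$. The big Hecke algebra $\T$ is the closed $R$-subalgebra generated by the Hecke operators in (i). Let $\T^+$ be the closure of $\T[\LL]$.

\begin{thm}\label{thm:hecke}
The ring $\T^+$ is commutative. For every $\pi$ in the Katz range, the Hecke eigenvalues of $\pi$ extend to a continuous homomorphism $\T^+\to R$ that sends $\LL$ to $L_p(\pi)$.
\end{thm}

Since one operator accounts for all $\pi$, it forces congruences between the $L$-values of different representations. Let $Z\cong\Z_p^e$ be the Galois group of a $\Z_p^e$-extension of $F$.

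\begin{thm}\label{thm:finite}
For each $\pi$ in the Katz range there is an element $\LL(\pi)\in R[[Z]]$ whose value at every finite order character $\eta$ of $Z$ is $L_p(\pi\otimes\eta)$. As $\pi$ runs through the Katz range, with arbitrary weight and arbitrary level at $p$, the reductions of the $\LL(\pi)$ in $\F[[Z]]$ form a finite set.

More precisely, let $U_1$ be a level whose $p$-part is a pro-$p$ group. The $\pi$ that contribute in degree $q$ and have residual Hecke eigensystem $\mathfrak m$ give at most $\dim H^q(Y_{U_1},\F)[\mathfrak m]$ different reductions.
\end{thm}

Thus for $Z\cong\Z_p$, the $\lambda$-invariants of the $\LL(\pi)$ with non-zero reduction are bounded in terms of $n$, $F$, $Z$ and $U^p$. Here are three special cases of the construction.
\begin{enumerate}
\item For $n=1$ and $F=K$, the operator $\LL$ is convolution with the Katz measure.
\item Let $n=2$ and $F=K$. Let $f$ be a Bianchi newform of weight $2$, not necessarily a base change, and let $\lambda$ be a Hecke character of type $(x)\mapsto\overline x^jx^{-k}$, where $k\geq2$ and $j\geq0$. Apart from the factors at $S$ and $p$, the eigenvalue of $\LL$ at $f\otimes\lambda$ is
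\[
2\pi i\,a^{2k}b^{2j}(k-1)!\,(k-2)!\,L(f,\lambda,0).
\]
\item The operator preserves the finite-dimensional space $H^q(Y_U,\F)[\mathfrak m]$. Its eigenvalues there attach $L$-values modulo $p$ to $\mathfrak m$, whether or not $\mathfrak m$ lifts to characteristic zero.
\end{enumerate}

Let us sketch the proof. The space $W=M_n(F)$ has dimension $N=n^2d$ over $K$, and $Y_U$ has dimension $N-1$. In \S\ref{s:cocycle} we show that products of $N$ copies of Katz's Eisenstein measure form an $(N-1)$-cocycle for $\GL(W)$. Its restriction to $G\times G$ is a class of middle degree on $Y_U\times Y_U$, which we use in \S\ref{s:operator} as the kernel of $\LL$. In \S\ref{s:eigenvalues} we unfold this kernel. Each invertible matrix contributes a Thom form of a Hecke correspondence, and the resulting sum of Hecke operators is the zeta integral of Godement--Jacquet \cite{GJ}.

The cocycle is a variant of known ones. Eisenstein cocycles in higher rank go back to Sczech \cite{Sc}, and the use of products of Kronecker--Eisenstein series over $K$ to Colmez \cite{Co}. Borisov--Gunnells \cite{BG} showed that products of two Eisenstein series satisfy the Manin relations modulo Eisenstein series. The differential form of \S\ref{s:cocycle} and its evaluation on cones are modelled on Bergeron--Charollois--Garc\'ia \cite{BCG}, and \cite{KS} constructs measure-valued classes by coherent methods. We give a direct construction because we need a class for the full group of rational points, with no auxiliary smoothing prime and with a trivialisation along the boundary.

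We end with what is not proved. In its strict form the prediction of \cite{Lo} would place $\LL$ in $\T$ itself, and we only obtain an element of $\T^+$. On any part of the cohomology where all Hecke and $G(F_p)$-equivariant endomorphisms come from $\T$, the distinction disappears. We do not establish such a multiplicity one statement, and this is why Theorem \ref{thm:finite} gives finitely many reductions for each $\mathfrak m$ rather than a single one.

\section{Preliminaries}

We identify both $K_\p$ and $K_{\pb}$ with $\Q_p\subset\C_p\cong\C$, so that $x\in K$ has images $x$ and $\overline x$ respectively. For $t\in\Q_p^\times$ put $\chi(t)=t|t|_p\in\Z_p^\times$; elements of $K$ are inserted into $\chi$ through $K_\p$. Let $\psi$ be the standard additive character of $\Q_p$, and put $\psi_v=\psi\circ\Tr_{F_v/\Q_p}$.

Let $W$ be a $K$-vector space of dimension $N$ with dual $W^*$. Write $W_\p$, $W_{\pb}$ and $W_\C$ for its extensions of scalars, and $W^p$ for its points over the finite adeles prime to $p$. A polynomial $P(\xi,\overline x)$ on $W_\C^*\times W_\C$, holomorphic in $\xi$ and antiholomorphic in $x$, is then also a continuous function on $W_\p^*\times W_{\pb}$.

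For an open set $\VV\subset W_\p^*\times W_{\pb}$, a \emph{test function} is a locally constant function $\phi$ with compact support on $W^p\times\VV$. By its \emph{$p$-support} we mean the projection of its support to $\VV$. Let $\mathcal D(\VV)$ be the module of additive maps from $\Z$-valued test functions to $R$. Its elements are measures: they integrate continuous functions with compact support, and they can be glued over open covers of $\VV$. Fix a non-zero translation invariant $N$-form $d\xi$ on $W^*$, defined over $K$, and let $|dy|$ be the associated Haar measure on $W_\p^*$. The partial Fourier transform
\[
\check\phi(x)=\int_{W_\p^*}\phi(x^p,y,x_{\pb})\,\psi(-y(x_\p))\,|dy|
\]
is a Schwartz function on the finite adelic points of $W$.

Our only $p$-adic input is the case $W=K$, with the standard form $d\xi$.

\begin{thm}[Katz]\label{thm:katz}
There are $a,b\in\C^\times$ and $\mu\in\mathcal D(\Q_p^\times\times\Q_p^\times)$ such that, for all test functions $\phi$ and all $m,l\geq0$,
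\[
\int\phi(x^p,y,x)\,y^mx^l\,d\mu=a^{m+1}b^l\,m!\left.\sum_{x\in K^\times}\check\phi(x)\frac{\overline x^l}{x^{m+1}|x|^{2s}}\right|_{s=0}.
\]
\end{thm}

This is the two-variable Eisenstein measure of \cite{Ka76}, evaluated at the curves $\C/\Omega\mathfrak a$ with $\mathfrak a$ prime to $p$; see also \cite[\S5]{Ka78} and, for tame level, \cite{HT}. It is usually stated for $p$-support in $\Z_p^\times\times\Z_p^\times$. The general case follows by cutting $\phi$ into pieces and rescaling each piece by some $\gamma\in K^\times$. Indeed, replacing $\phi$ by $\phi(\gamma x^p,\gamma^{-1}y,\overline\gamma x)$ multiplies the right hand side by $\chi(\gamma)\gamma^m\overline\gamma^{-l}$, and $\chi(\gamma)$ is a unit.

Let $\mathcal C$ be the cone of tuples $h=(h_\sigma)_{\sigma\in\Sigma}$ of positive definite Hermitian $n\times n$ matrices. The connected group $G(F\otimes\R)=\GL_n(\C)^\Sigma$ acts on it by $h\mapsto ghg^*$. With $\A_f$ the finite adeles of $F$, put
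\[
X=\mathcal C/\R_{>0},\qquad Y_U=G(F)\backslash\bigl(X\times G(\A_f)/U\bigr).
\]
Then $Y_U$ is an oriented manifold of dimension $n^2d-1$. We write $\overline Y_U$ for its Borel--Serre compactification \cite{BS}. The sections of the local system $M$ satisfy $f(h,gu)=u_p^{-1}f(h,g)$.

The representation $\rho$ extends continuously to $G(F_p)$. If $V^0\subset V_{k,j}$ is a $U_p$-stable lattice, then $f\mapsto\rho(g_p)f$ identifies $H^q(Y_U,V^0)\otimes\Q$ with the usual cohomology $H^q(Y_U,V_{k,j})$. This is how (ii) of Theorem \ref{thm:main} is to be read. The contribution of a cuspidal $\pi$ to this group is a sum of copies of $\pi_f^U$, and it lies in the image of compactly supported cohomology \cite{Bo}.

Finally we recall two facts from \cite[Theorem 3.3 and Lemma 6.10]{GJ}. Give $U_v$ volume one, and for $\Re s\gg0$ consider the operator
\[
Z_v(s,\Phi)=\int_{G(F_v)}\Phi(g)|\det g|_v^s\,\pi_v(g)\,dg\quad\text{on }\pi_v^{U_v}.
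\]

\begin{prop}\label{prop:GJ}
If $U_v=G(\mathcal O_v)$ and $\Phi=\mathbf 1_{M_n(\mathcal O_v)}$, then $Z_v(s,\Phi)=L(s+\frac{1-n}2,\pi_v)$. If the self-dual Fourier transform of $\Phi$ with respect to $\psi_v(\tr xy)$ is $\mathbf 1_{U_v}$, then $Z_v(s,\Phi)=\gamma(s+\frac{1-n}2,\pi_v,\psi_v)^{-1}$.
\end{prop}

\section{A cocycle made of products of Eisenstein series}\label{s:cocycle}

In this section $W$ is any $K$-vector space of dimension $N$, and $\VV$ is an open subset of $(W_\p^*\setminus0)\times(W_{\pb}\setminus0)$. Let $\mathcal H$ be the cone of positive definite Hermitian forms $A$ on $W_\C^*$. For $A\in\mathcal H$ let $H=A^{-1}$ be the dual form on $W_\C$, linear in the first variable. Each $x\in W$ defines a map
\[
\xi=\xi_x:\mathcal H\to W_\C^*,\qquad A\mapsto H(\cdot,x).
\]
For a test function $\phi$ and a polynomial $P$ we define the $N$-form
\[
\theta(\phi,P)=\sum_{x\in W}\check\phi(x)\,P(\xi,\overline x)\,e^{-\xi(x)}\,d\xi
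\]
on $\mathcal H$. Each term is the pull-back under $\xi_x$ of a holomorphic form of top degree, so $\theta$ is closed. An element $\gamma\in\GL(W)$ multiplies $d\xi$ by $(\det\gamma)^{-1}$ and $|dy|$ by $|\det\gamma|_p^{-1}$. Hence
\begin{equation}\label{eq:equiv}
\gamma^*\theta(\gamma\phi,\gamma P)=\chi(\det\gamma)^{-1}\theta(\phi,P).
\end{equation}
We will integrate $\theta$ over cones whose edges may lie on the boundary of $\mathcal H$.

\begin{dfn}
A \emph{vertex} is either an element of $\mathcal H$ or a non-zero vector $v\in W$. In the second case we call it \emph{rational} and let it stand for the semidefinite form $y\mapsto|y(v)|^2$. A tuple of vertices is \emph{admissible} at $z=(y,x)\in\VV$ if $y(v)\neq0$ for each of its rational vertices $v$, and $x$ lies in no proper subspace of $W_{\pb}$ spanned by rational vertices of the tuple.
\end{dfn}

Admissibility is an open condition on $z$, and it passes to subtuples. We fix Hermitian norms on $W_\C$ and $W_\C^*$.

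\begin{lem}\label{lem:decay}
Let $(a_0,\dots,a_r)$ be admissible at every point of the $p$-support of $\phi$, and suppose that $\sum a_i$ is definite. Pull $\theta(\phi,P)$ back to $\R_{>0}^{r+1}$ by $A=\sum t_ia_i$. Then its coefficients and their derivatives are
\[
O\bigl(\exp(-c\|A\|-c\|A^{-1}\|)\bigr)
\]
for some $c>0$. The estimate is uniform when the definite vertices vary in compact sets.
\end{lem}

\begin{proof}
Each coefficient is a finite sum of terms
\[
Q(A,A^{-1})\sum_x\check\phi(x)Q'(x,\overline x)e^{-H(x,x)}
\]
with polynomials $Q,Q'$, where $x$ runs through a fixed lattice. The same holds for the derivatives. We bound the inner sum in two ways.

Let $\epsilon$ be the least eigenvalue of $A$. Choose $c_0>0$ smaller than the least eigenvalue of each definite subsum of $\sum a_i$, and let $I=\{i:t_i>\epsilon/c_0\}$. Then $\sum_{i\in I}a_i$ is not definite. So the vertices indexed by $I$ are rational and span a proper subspace $W_0$, which is one of finitely many. If $\check\phi(x)\neq0$, then $x\notin W_0$ by admissibility. As $x$ lies in a lattice, there is a unit vector $y\in W_\C^*$ that kills $W_0$ and has $|y(x)|\gg1$. Since $A(y,y)\ll\epsilon$, the Cauchy--Schwarz inequality gives $H(x,x)\gg1/\epsilon$. The sum is therefore at most a polynomial in $\|A\|$ and $\|A^{-1}\|$ times $\exp(-c\|A^{-1}\|)$.

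Now apply Poisson summation. We obtain a sum of polynomials times $\exp(-c'A(y,y))$, where $c'>0$ is a constant and $y$ runs through a fixed lattice in $W^*$. By Fourier inversion at $\p$, only those $y$ occur that are first coordinates of points of the $p$-support of $\phi$. For these, admissibility gives $a_i(y,y)\gg1$ for every $i$, and hence $A(y,y)\gg\|A\|$. So the sum is also at most a polynomial times $\exp(-c\|A\|)$. The geometric mean of the two bounds proves the lemma.
\end{proof}

For a tuple that is admissible on the $p$-support of $\phi$, we may now define
\[
\Theta[a_1,\dots,a_N](\phi,P)=\int_{\R_{>0}^N}\theta(\phi,P),\qquad A=\sum t_ia_i,
\]
with the convention that this is zero if $\sum a_i$ is not definite. By Lemma \ref{lem:decay}, the pull-back of $\theta$ extends to a smooth and rapidly decreasing form on the closed orthant, which vanishes wherever $A$ is degenerate. Stokes' theorem gives
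\begin{equation}\label{eq:cocycle}
\sum_{i=0}^N(-1)^i\,\Theta[a_0,\dots,\widehat{a_i},\dots,a_N](\phi,P)=0
\end{equation}
for every admissible $(N+1)$-tuple.

On rational vertices $\Theta$ is a product of Eisenstein series. Let $v_1,\dots,v_N$ be a basis of $W$. Use the coordinates $x=\sum x_iv_i$ and $\xi_i=\xi(v_i)$, and write $d\xi=\Delta\,d\xi_1\cdots d\xi_N$ with $\Delta\in K^\times$. The basis is admissible at $(y,x)$ exactly when all $x_i$ and $y_i$ are non-zero. On this open set we define the $R$-valued measure
\[
\EE[v_1,\dots,v_N]=\chi(\Delta)\,\mu^{\otimes N}.
\]
For linearly dependent vectors we put $\EE[v_1,\dots,v_N]=0$.

\begin{prop}\label{prop:product}
If $P$ is homogeneous of degree $m$ in $\xi$ and of degree $l$ in $\overline x$, then
\[
\int\phi P\,d\EE[v_1,\dots,v_N]=(-1)^Na^{m+N}b^l\,\Theta[v_1,\dots,v_N](\phi,P).
\]
Consequently the measures $\EE$ satisfy the relation \eqref{eq:cocycle}, and they transform under $\GL(W)$ by the character in \eqref{eq:equiv}.
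\end{prop}

\begin{proof}
We may assume that the $v_i$ form a basis, that $\phi=\bigotimes\phi_i$, and that $P=\prod\xi_i^{m_i}\overline x_i^{l_i}$. Put $u_i=1/t_i$. Then $H(x,x)=\sum u_i|x_i|^2$ and $\xi_i=u_i\overline x_i$, while $\check\phi=|\Delta|_p\bigotimes\check\phi_i$. Thus
\[
\Theta[v_1,\dots,v_N](\phi,P)=(-1)^N\chi(\Delta)\prod_{i=1}^N\int_0^\infty\sum_{x\in K}\check\phi_i(x)\,\overline x^{\,l_i+m_i+1}e^{-u|x|^2}u^{m_i}\,du.
\]
If we insert $u^s$, the $i$-th integral becomes an entire function of $s$ by Lemma \ref{lem:decay}. For $\Re s\gg0$ it equals $\Gamma(m_i+1+s)\sum\check\phi_i(x)\overline x^{l_i}x^{-m_i-1}|x|^{-2s}$. The formula now follows from Theorem \ref{thm:katz}. The last assertion is the case $P=1$.
\end{proof}

To get a group cocycle from $\EE$, we let the cones depend on the point of $\VV$. Let $C_q(z)$ be the free abelian group on the $(q+1)$-tuples admissible at $z$, with the usual boundary map. Let $\Gamma$ be a group that acts linearly on $W$ and preserves $\VV$, and let $L_\bullet$ be an augmented complex of free $\Z[\Gamma]$-modules in degrees $\geq0$. A \emph{cone decomposition} of $L_\bullet$ is a family of augmentation-preserving chain maps $f_z:L_\bullet\to C_\bullet(z)$, for $z\in\VV$, such that $f_{\gamma z}(\gamma l)=\gamma f_z(l)$ and $z\mapsto f_z(l)$ is locally constant for each $l$.

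\begin{lem}\label{lem:cones}
There is a cone decomposition of $L_\bullet$ that uses only rational vertices. Any two cone decompositions are related by an equivariant, locally constant family of chain homotopies. If both use only rational vertices, the homotopies can be chosen with the same property.
\end{lem}

\begin{proof}
Take finitely many tuples admissible at $z=(y,x)$. Choose $v\in W$ such that $y(v)\neq0$, and such that $v\notin(W_0)_{\pb}+K_{\pb}x$ whenever $W_0$ has codimension at least two and is spanned by rational vertices of one of the tuples. This excludes finitely many proper subspaces of $W$, so it is possible. Adding $v$ to any of the tuples preserves admissibility at $z$, and hence near $z$.

So a locally constant family of cycles (of augmentation zero in degree $0$) is locally the boundary of a cone. Refining to a partition of $\VV$ into compact open sets, we see that it is the boundary of a locally constant family of chains. The maps and homotopies are now constructed in the usual way, by induction on the degree, on a $\Z[\Gamma]$-basis of $L_\bullet$.
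\end{proof}

Suppose that $f$ uses only rational vertices. For $l\in L_{N-1}$ we write $\EE f(l)\in\mathcal D(\VV)$ for the measure that agrees with $\EE[f_z(l)]$ near each $z$. By Proposition \ref{prop:product}, $\EE f$ vanishes on boundaries. We define $\Theta f$ in the same way for arbitrary $f$, by cutting $\phi$ into pieces with small $p$-support.

\section{Constructing the operator}\label{s:operator}

From now on $W=M_n(F)$, so $N=n^2d$. We identify $W^*$ with $W$ through $\Tr(xy)$, where $\Tr=\Tr_{F/K}\circ\tr$. The group $G\times G$ acts by
\[
x\mapsto g_1xg_2^{-1}\quad\text{on }W,\qquad y\mapsto g_2yg_1^{-1}\quad\text{on }W^*.
\]
Its determinant on $W$ is $\delta(g_1)/\delta(g_2)$, where $\delta(g)=N_{F/K}(\det g)^n$.

Let $\VV$ be the set of $(y,x)$ with $y$ and $x$ invertible. The coordinate $u=(y^{-1},x)$ identifies $\VV$ with $G(F_p)$, and the action becomes $u\mapsto g_1ug_2^{-1}$. Put $\Gamma=G(F)\times G(F)$ and
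\[
\EE'=\chi(\delta(y))^{-1}\EE.
\]
The factor is a continuous function with unit values, and it cancels the character in \eqref{eq:equiv}. So $\EE'$ is $R$-valued and $\Gamma$-equivariant.

Let $L_\bullet$ be a free $\Z[\Gamma]$-resolution of $\Z$, and let $f$ be a cone decomposition with rational vertices. Then $\EE'f$ defines a class in $H^{N-1}(\Gamma,\mathcal D(\VV))$. By itself this class only gives a map from compactly supported to ordinary cohomology, so we refine it.

Let $B_\bullet$ be the simplicial chain complex of the building of proper non-zero subspaces of $F^n$. The group $\Gamma$ acts on it through the second factor. Let $\varepsilon:B_\bullet\otimes L_\bullet\to L_\bullet$ be induced by the augmentation, and write $H^*(\Gamma,B;E)$ for the cohomology of $\Hom_\Gamma(\operatorname{Cone}\varepsilon,E)$. For $n=1$ we have $B_\bullet=0$.

\begin{lem}\label{lem:relative}
The class of $\EE'f$ lifts to a class $\kappa\in H^{N-1}(\Gamma,B;\mathcal D(\VV))$.
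\end{lem}

\begin{proof}
For a proper non-zero subspace $Q\subset F^n$, let $W_Q=\{v\in W:vQ=0\}$. This is a non-zero left ideal, and $(W_Q)_{\pb}$ has no invertible element. So if $(y,x)\in\VV$, any tuple of vectors $v\in W_Q$ with $\Tr(yv)\neq0$ is admissible at $(y,x)$. Such vectors exist, because $y$ is invertible and the trace does not vanish on a non-zero left ideal.

The induction in Lemma \ref{lem:cones} therefore gives a cone decomposition $f'$ of $B_\bullet\otimes L_\bullet$ that sends $(Q_0\subsetneq\dots\subsetneq Q_r)\otimes l$ to chains with vertices in $W_{Q_0}$. This requirement is compatible with faces, since $W_{Q_1}\subset W_{Q_0}$. No tuple occurring in $f'$ spans $W$, so $\EE'f'=0$. Choose a homotopy $h$ with rational vertices such that $f\varepsilon-f'=\partial h+h\partial$. Then $(\EE'f)\varepsilon=(\EE'h)\partial$. Up to the sign convention for the cone, $(\EE'f,\EE'h)$ is the required cocycle.
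\end{proof}

We fix such a lift $\kappa$. The Borel--Serre bordification of $X$ is contractible, and its boundary has the equivariant homotopy type of the building \cite{BS}. Hence, for levels $U,U'$ and a $U_p\times U'_p$-module $E$,
\[
H^*\bigl(\Gamma,B;\Map_{U\times U'}(G(\A_f)^2,E)\bigr)=H^*(\overline Y_U\times\overline Y_{U'},\ \overline Y_U\times\partial\overline Y_{U'};E).
\]

Let $M,M'$ be coefficient modules for $U,U'$. Let $\varphi:W^p\times G(F_p)\to\Hom(M',M)$ be a function with compact support, locally constant modulo each $p^m$, such that
\[
\varphi(u_1^{-1}wu_2)=u_{1,p}^{-1}\,\varphi(w)\,u_{2,p}\qquad(u_1\in U,\ u_2\in U').
\]
A measure $\nu$ determines the function $(g_1,g_2)\mapsto\int\varphi(g_1^{-1}wg_2)\,d\nu(w)$. This rule is a $\Gamma$-equivariant map
\[
\mathcal D(\VV)\longrightarrow\Map_{U\times U'}\bigl(G(\A_f)^2,\Hom(M',M)\bigr),
\]
and we write $\kappa(\varphi)$ for the image of $\kappa$. Since $\overline Y_{U'}$ is a compact oriented manifold of dimension $N-1$ with boundary, we obtain an operator
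\[
T(\varphi):H^q(Y_{U'},M')\to H^q(Y_U,M),\qquad \alpha\mapsto p_{1*}\bigl(\kappa(\varphi)\cup p_2^*\alpha\bigr).
\]
The sign of $p_{1*}$ is fixed by the projection formula $p_{1*}(\zeta\cup p_1^*\beta)=p_{1*}\zeta\cup\beta$.

\begin{dfn}
Let $\Phi^p=\prod_{v\in S}\mathbf 1_{U_v}\cdot\prod_{v\notin S,\,v\nmid p}\mathbf 1_{M_n(\mathcal O_v)}$, and put
\[
\varphi_{U,M}(x^p,u)=\Phi^p(x^p)\,\mathbf 1_{U_p}(u)\,u|_M.
\]
On $H^q(Y_U,M)$ we define $\LL=c^{-1}T(\varphi_{U,M})$. Here $c\in R^\times$ is a constant, independent of $q$, $U$ and $M$, that is specified at the end of \S\ref{s:eigenvalues}.
\end{dfn}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By construction, $\varphi\mapsto\kappa(\varphi)$ commutes with maps of coefficients and with translation by $G(\A_f)^2$. In particular it commutes with restriction and trace in either variable.

If $r:M\to M'$ is $U_p$-equivariant, then $r\varphi_{U,M}=\varphi_{U,M'}r$, so $\LL$ commutes with $r$. Conjugation by $g\in G(F_p)$ carries $\varphi_{U,M}$ to the function attached to $gUg^{-1}$ and the conjugate module, so $\LL$ commutes with translations.

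Let $U'\subset U$ and let $\pi_0:Y_{U'}\to Y_U$ be the covering map. The trace of $\varphi_{U',M}$ from $U'$ to $U$ in the second variable is $\varphi_{U,M}$. By the projection formula, $T(\varphi_{U',M})\pi_0^*=\pi_0^*T(\varphi_{U,M})$.

Finally, let $t$ be an element of the spherical Hecke algebra at a place $v\notin S$ prime to $p$. Composing $T(\varphi_{U,M})$ with $t$ on the left or on the right replaces $\Phi_v=\mathbf 1_{M_n(\mathcal O_v)}$ by $t*\Phi_v$ or by $\Phi_v*t$. These functions agree on $G(F_v)$, because the spherical Hecke algebra is commutative. They are locally constant on $M_n(F_v)$, so they agree everywhere.
\end{proof}

\section{The eigenvalues of $\LL$}\label{s:eigenvalues}

Fix a weight satisfying \eqref{eq:range}, a level $U$, and a $U_p$-stable lattice $V^0$ in $V=V_{k,j}$. Put $\phi=\Phi^p\otimes\mathbf 1_{U_p}$ and
\[
P(\xi,\overline x)=\bigotimes_{\sigma\in\Sigma}\det(\xi_\sigma)^{-n}\,{}^t\rho_{k_\sigma}(\xi_\sigma)\otimes\rho_{j_\sigma}(\overline{x_\sigma}).
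\]
Condition \eqref{eq:range} says exactly that $P$ is a polynomial. It has values in $\End V$, degree $|k|-N$ in $\xi$, and degree $|j|$ in $\overline x$. As a function on $\VV$ it equals $\delta(y)^{-1}\rho(u)$.

Let $\mathcal P=(\mathcal C\times\mathcal C)/\R_{>0}$, which is an $\R_{>0}$-bundle over $X\times X$. We map it equivariantly to $\mathcal H$ by
\[
H(x,x)=\sum_\sigma\tr\bigl(x_\sigma^*h_{1,\sigma}^{-1}x_\sigma h_{2,\sigma}\bigr),\qquad\text{so that}\qquad \xi=h_2x^*h_1^{-1}.
\]
The fibres of $\mathcal P$ map bijectively to rays of $\mathcal H$. On $\mathcal P\times G(\A_f)^2$ define
\begin{equation}\label{eq:kernel}
\vartheta=\sum_{x\in M_n(F)}\check\phi(g_1^{-1}xg_2)\,P(\xi,\overline x)\,e^{-\xi(x)}\,d\xi.
\end{equation}
By Lemma \ref{lem:decay} this form decreases rapidly at both ends of each fibre, locally uniformly on $X\times X$. Its fibre integral $\overline\vartheta$ is a closed $(N-1)$-form on $Y_U\times Y_U$.

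\begin{lem}\label{lem:derham}
The image of $\kappa(\varphi_{U,V^0})$ in $H^{N-1}(Y_U\times Y_U,V\boxtimes V^\vee)$ is $\pm a^{|k|}b^{|j|}[\overline\vartheta]$. The sign depends only on the orientations.
\end{lem}

\begin{proof}
Write $g=(g_1,g_2)$. Under the identification of local systems in \S2, the image is represented by the cocycle
\[
l\longmapsto\Bigl(g\mapsto\int(g\phi)\,\rho(u)\,d\EE'f(l)\Bigr).
\]
The integral equals $\int\phi_gP\,d\EE f(l)$, where $\phi_g=|\delta(y)|_p^{-1}g\phi$. On the support of $g\phi$ we have $|\delta(y)|_p=|\delta(g_{2,\p})/\delta(g_{1,\p})|_p$. This is also the Jacobian factor in the Fourier transform of $g\phi$, so $\check\phi_g(x)=\check\phi(g_1^{-1}xg_2)$.

By Proposition \ref{prop:product}, the cocycle is $(-1)^Na^{|k|}b^{|j|}\,\Theta f(l)(\phi_g,P)$. By \eqref{eq:cocycle} and Lemma \ref{lem:cones}, its class does not change if we replace $f$ by a cone decomposition that is independent of $z$ and uses only vertices in $\mathcal H$. For such a decomposition, $\Theta$ is obtained by integrating $\theta$ along the rays of $\mathcal H$ and then over straight simplices in $\mathcal H/\R_{>0}$. This is the usual passage from a closed equivariant form on a contractible space to a group cocycle. Pulling back along the equivariant map $X\times X\to\mathcal H/\R_{>0}$ gives the lemma.
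\end{proof}

Since $\check\phi$ is supported on invertible matrices at $\pb$, only $x\in G(F)$ occur in \eqref{eq:kernel}. These form one $\Gamma$-orbit, so it suffices to understand the term $x=1$. For this term $\xi=h_2h_1^{-1}$, and $\nu(\xi)=\prod_\sigma\det\xi_\sigma$ is positive. For $s\in\C$ put
\[
\omega_s=\nu(\xi)^sP(\xi,1)\,e^{-\sum_\sigma\tr\xi_\sigma}\,d\xi,\qquad
\Gamma_k(s)=(2\pi i)^{dn(n-1)/2}\prod_{\sigma,r}\Gamma(s+k_{\sigma,r}-r+1).
\]
The form $\omega_s$ is equivariant for the diagonal action of $G(F\otimes\R)$. It is closed for every $s$, because it is locally the pull-back of a holomorphic form of top degree.

Choose a $K$-basis of $W^*$ for which $d\xi$ is the product of the coordinate differentials, and let $\mathfrak d\in K^\times$ be the discriminant of the trace form in this basis.

\begin{lem}\label{lem:thom}
Let $\alpha$ and $\beta$ be closed forms with compact support on $Y_U$, of complementary degrees, with values in $V$ and $V^\vee$. If $\Re s$ is large in terms of the weight, then
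\[
\int_{G(F)\backslash(\mathcal P\times G(\A_f)/U)}\omega_s\wedge p_2^*\alpha\wedge p_1^*\beta=c_\infty\Gamma_k(s)\int_{Y_U}\alpha\wedge\beta.
\]
Here $c_\infty^2=\pm\mathfrak d^{-1}$, and $c_\infty$ depends only on $d\xi$ and the orientations.
\end{lem}

\begin{proof}
Write $\xi=\exp(D)$, where $D$ is self-adjoint with respect to $h_1$. This makes $p_1:\mathcal P\to X$ an equivariant vector bundle. The homotopy $D\mapsto tD$, for $0\leq t\leq1$, gives
\[
p_2^*\alpha-p_1^*\alpha=d\zeta.
\]
Use invariant metrics on $X$ and on the flat bundle $V$. The form $\alpha$ is bounded, and parallel transport and the differential of the exponential map grow at most exponentially. So $\zeta=O(e^{C\|D\|})$, with $C$ depending only on the weight.

For $\tau>0$ and real $t$ we have $-e^t+\tau t\leq-\tau|t|+O_\tau(1)$. Applying this to the eigenvalues of $D$ gives $\omega_s=O(e^{(C-\Re s)\|D\|})$. For large $\Re s$ we can therefore use Stokes' theorem to replace $p_2^*\alpha$ by $p_1^*\alpha$.

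It remains to integrate $\omega_s$ over the fibre $h_1=1$, on which $\xi=h_2$ runs through $\mathcal C$. On this fibre $d\xi$ is $c_\infty(2i)^{dn(n-1)/2}$ times Lebesgue measure. For each $\sigma$ we need the gamma integral of the Hermitian cone (see \cite[Chapter VII]{FK}),
\[
\int_{h>0}e^{-\tr h}\det(h)^{s-n}\rho_\lambda(h)\,dh=\pi^{n(n-1)/2}\prod_{r=1}^n\Gamma(s+\lambda_r-r+1).
\]
To verify it, note that the left hand side commutes with $\mathrm U(n)$ and is therefore a scalar. Write $h=t^*t$, with $t$ upper triangular and positive on the diagonal. The highest weight matrix coefficient of $\rho_\lambda(h)$ is $\prod t_{rr}^{2\lambda_r}$, and $dh=2^n\prod t_{rr}^{2(n-r)+1}\,dt$. The integral then factors into the stated product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Take a class in the contribution of $\pi$ to $H^q(Y_U,V)$, and represent it by a closed form $\alpha$ with compact support. Let $\beta$ be as in Lemma \ref{lem:thom}, and consider
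\[
I(s)=\int_{\Gamma\backslash(\mathcal P\times(G(\A_f)/U)^2)}
\nu(h_2h_1^{-1})^s\,|\det(g_1^{-1}g_2)|^s\;\vartheta\wedge p_2^*\alpha\wedge p_1^*\beta,
\]
where $|\cdot|$ is the norm on finite ideles. The inserted factor is $\Gamma$-invariant by the product formula. The function $I(s)$ is entire, because $\alpha$ and $\beta$ have compact support and $\vartheta$ decreases rapidly along the fibres.

On the image of compactly supported cohomology, $T(\varphi)$ depends only on the image of $\kappa(\varphi)$ in absolute cohomology. So Lemma \ref{lem:derham} gives
\begin{equation}\label{eq:I0}
\int_{Y_U}T(\varphi_{U,V^0})\alpha\wedge\beta=\pm a^{|k|}b^{|j|}I(0).
\end{equation}

For $\Re s\gg0$ the sum over $x$ and the integral converge absolutely. Indeed, over a compact part of $X\times X$, the fibre integral of the absolute value of the term indexed by $x$ is $O(\|x\|^{C-2nd\Re s})$. We can therefore unfold the sum to the term $x=1$, whose stabiliser is the diagonal copy of $G(F)$. Write $g_2=g_1g$ and apply Lemma \ref{lem:thom} to each Hecke translate of $\alpha$. This gives
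\[
I(s)=c_\infty\Gamma_k(s)\sum_{g\in U\backslash G(\A_f)/U}\check\phi(g)\,|\det g|^s\int_{Y_U}[UgU]\alpha\wedge\beta.
\]

The sum of Hecke operators is the product of the local operators $Z_v(s,\check\phi_v)$. At the places in $S$ or above $\pb$ we have $\check\phi_v=\mathbf 1_{U_v}$, and the local operator is the identity. At $\p$, the self-dual measure is $|\mathfrak d|_p^{1/2}|dy|$, so $\check\phi_\p$ is $|\mathfrak d|_p^{-1/2}$ times the self-dual inverse Fourier transform of $\prod_{v\mid\p}\mathbf 1_{U_v}$. By Proposition \ref{prop:GJ},
\[
I(s)=c_\infty|\mathfrak d|_p^{-1/2}\,\Gamma_k(s)\,
\frac{L^{S,p}(s+\frac{1-n}2,\pi)}{\prod_{v\mid\p}\gamma(s+\frac{1-n}2,\pi_v,\psi_v)}\int_{Y_U}\alpha\wedge\beta.
\]
This identity extends to all $s$. By \eqref{eq:range}, $\Gamma_k(0)$ is finite and non-zero. Choosing $\alpha$ and $\beta$ with non-zero pairing, we see that the quotient in \eqref{eq:Lp} is holomorphic at the point where it is evaluated.

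Now set $s=0$ and use \eqref{eq:I0}. Since $\beta$ is arbitrary, Poincar\'e duality gives
\[
T(\varphi_{U,V^0})[\alpha]=c\,L_p(\pi)[\alpha],\qquad c=\pm c_\infty|\mathfrak d|_p^{-1/2}.
\]
The constant $c$ is independent of the degree, the level and the weight. It is a unit of $R$, because $c^2=\pm\chi(\mathfrak d)^{-1}$. This is the constant in the definition of $\LL$.
\end{proof}

\section{Congruences between $p$-adic $L$-functions}

The spaces $Y_U$ have the homotopy type of finite complexes, and $R$ is a valuation ring. So if $M$ is finite free over $R$, then $H^q(Y_U,M)$ is finitely presented and its torsion-free quotient is free. Moreover the natural maps
\begin{equation}\label{eq:uct}
H^q(Y_U,M)/p^m\to H^q(Y_U,M/p^m),\qquad H^q(Y_U,M)\otimes\F\to H^q(Y_U,M\otimes\F)
\end{equation}
are injective.

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Commutativity follows from Theorem \ref{thm:main}(i). Let $\pi$ contribute to $H^q(Y_U,V_{k,j})$, and choose a primitive vector $w$ belonging to $\pi$ in the torsion-free quotient of $H^q(Y_U,V^0)$. By Theorem \ref{thm:main}(ii), any polynomial $t$ in $\LL$ and the Hecke operators acts on $w$ by a scalar $t(\pi)\in R$. If $t$ kills $H^q(Y_U,V^0/p^m)$, then \eqref{eq:uct} shows that $p^m$ divides $t(\pi)$. So $t\mapsto t(\pi)$ is well defined and continuous on a dense subring of $\T^+$. It extends to $\T^+$ because $R$ is complete.
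\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $Z'$ be a finite quotient of $Z$, and let $\lambda:\A_f^\times\to Z'$ be the reciprocity map. It is trivial on $F^\times$ and on $\det U^p$. For a coefficient module $M$, let $M[Z']=M\otimes R[Z']$, with $u\in U_p$ acting by $u\otimes\lambda(\det u)^{-1}$. Multiplying sections by $\lambda(\det g)$ gives an isomorphism
\[
H^q(Y_U,M)\otimes R[Z']\cong H^q(Y_U,M[Z']).
\]
We transport $\LL$ to the left hand side. By Theorem \ref{thm:main}(i), the resulting operators are $R[Z']$-linear and compatible as $Z'$ varies. They define a measure $\LL_Z$ on $Z$ with values in $\End H^q(Y_U,M)$.

The measure $\LL_Z$ commutes with maps of coefficient modules and with pull-back. It also commutes with the Hecke operators, since the isomorphism only multiplies these by elements of $Z'$.

Take $M=V^0$ and specialise at a character $\eta$ of $Z'$. After pull-back to a level on which $\eta\circ\det$ is trivial, the isomorphism carries the contribution of $\pi$ into that of $\pi\otimes\eta$. Pull-back is injective in characteristic zero, so $\int\eta\,d\LL_Z$ acts on the contribution of $\pi$ by $L_p(\pi\otimes\eta)$. By Fourier inversion, $\LL_Z$ acts there through a scalar measure $\LL(\pi)$. This measure preserves a lattice, so it lies in $R[[Z]]$. This proves the first assertion.

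Now choose a level $U\subset U_1$ at which $\pi$ contributes in degree $q$, and let $M$ be the module coinduced from $V^0$ to $U_{1,p}$. Shapiro's isomorphism $H^q(Y_{U_1},M)\cong H^q(Y_U,V^0)$ is a pull-back followed by a map of coefficients, so it commutes with $\LL_Z$. Let $\mathcal K$ be the fraction field of the integral domain $\F[[Z]]$, and let $\overline{\LL(\pi)}\in\mathcal K$ be the reduction of $\LL(\pi)$. By \eqref{eq:uct}, the pair $(\mathfrak m,\overline{\LL(\pi)})$ is a system of eigenvalues of the Hecke operators and $\LL_Z$ on a subquotient of
\[
H^q(Y_{U_1},M\otimes\F)\otimes_\F\mathcal K.
\]

Since $U_{1,p}$ is a pro-$p$ group, $M\otimes\F$ is a successive extension of copies of the trivial module $\F$. For an extension $0\to M'\to M''\to M'''\to0$, the sequence
\[
H^q(Y_{U_1},M')\to H^q(Y_{U_1},M'')\to H^q(Y_{U_1},M''')
\]
is exact and commutes with all our operators. So the same system of eigenvalues occurs in the finite-dimensional space $H^q(Y_{U_1},\F)\otimes\mathcal K$, and it has a common eigenvector there. Thus $\overline{\LL(\pi)}$ is an eigenvalue of $\LL_Z$ on $H^q(Y_{U_1},\F)[\mathfrak m]\otimes\mathcal K$.

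This operator does not depend on $\pi$, which gives the stated bound. Only finitely many pairs $(q,\mathfrak m)$ occur in $H^*(Y_{U_1},\F)$, so the set of all reductions is finite.
\end{proof}

\end{document}
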